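# Deep resonances of the three disk scattering system: a quantization rule and a Weyl law

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the resonances of the symmetric three disk system at arbitrarily large imaginary part, for every sufficiently large ratio of the separation $R$ to the radius $a$. Apart from a bounded set and a sector of opening $(a/R)^{1/3}$ along the real axis, the resonances in the fourth quadrant correspond one-to-one to the solutions of a quantization rule. This holds in all symmetry classes, with an error that tends to zero with the depth. The number of these resonances with $|k|\le r$ is $\mathcal C r^2+O(r)$, and we compute $\mathcal C$. The proof starts from the exact multiscattering determinant.

## 1 Introduction

Geometrical periodic orbits describe the narrow resonances of the three disk system, but they miss many of the broad ones. Rosenqvist, Vattay and Wirzba [1] added the creeping orbits of the diffraction trace formula [2]. They found numerically, at $R:a=6$, that the exact and the semiclassical $A_1$ resonances can then be paired down to the subleading families. The agreement deteriorates where $\mathrm{Re}\,k$ is small and $|\mathrm{Im}\,k|$ is large. Wirzba [3] carried the comparison with periodic orbit expansions much further, and Ref. [4] obtained the leading strings of resonances for small disks.

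Rigorous results for several obstacles mostly concern strips or logarithmic neighbourhoods of the real axis. They include lattices of resonances for two convex bodies [5], fractal upper bounds [6] and conditional lower bounds [7]. For the whole nonphysical sheet there are upper bounds [8] and lower bounds on the order of growth [9]. Asymptotic counting laws are known for balls and radial potentials [10], where the variables separate. We know of no such law, and no labelling of the resonances with $|\mathrm{Im}\,k|$ comparable to $|k|$, for a system of several disks.

Here we prove both when $R:a$ is large. The resonances are given by

$$
i(\cos\chi)^{1-2\nu}\Big(\frac{ka}{2n}\Big)^{2\nu}\Big(\frac{n}{ikR}\Big)^{1/2}\Big(\frac{e\,ka^2}{4inR}\Big)^{n}e^{ikR+n\Phi+\Phi_1}=-1 .\tag{1}
$$

The angle $\chi\in\{0,\pm2\pi/3\}$ labels the rotation class, $n$ is a large integer, and $\nu\in\{0,1\}$. The small corrections $\Phi$ and $\Phi_1$, constructed below, are functions of $n/(ikR)$ and $ika/n$. The integer $n$ is a multipole order. It is much larger than $|ka|$, whereas a creeping wave has order close to $ka$.

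The idea of quantizing a complex invariant curve is taken from Melin and Sjöstrand [11]. Hitrik and Zworski [12] obtained a deep lattice of resonances in a separable problem. Our contour integrals are of the kind used in Ref. [13]. Section 2 develops the general tools, Sections 3 and 4 apply them to the disks, and Section 5 contains the theorem.

## 2 Waves on a closed chain of annuli

Let $n$ be a large integer and let $\tau,\eta$ be small complex parameters. Put

$$
t=\tau^3,\qquad \sigma=t/n,\qquad q=-t\eta^2/4,\qquad \epsilon=|\tau|+|\eta|+1/n .
$$

The letters $C,c$ denote positive absolute constants. Functions of $s$ are holomorphic and $2\pi i$-periodic, and $\mathrm{Re}\,s$ stays in a fixed bounded interval. We write $\Pi_\pm$ for the projections on the modes $e^{js}$ with $\pm j>0$.

We call a linear operator $K$ a *link* of width $\ell$ if it has the following property. Let $\|\cdot\|$ be the supremum on a strip $|\mathrm{Re}\,s-s_0|\le\ell$, and let $\|g\|$ be below a small constant. Then, on $|\mathrm{Re}\,s-s_0|\le1$,

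$$
K(e^{ng}h)=e^{n\mathcal K(g)}\big(L_gh+O(\|h\|/n)\big),\tag{2}
$$

$$
|\mathcal K(g)-g|\le C(|\tau|+|\eta|+\|g\|^2),\qquad |L_gh-h|\le C(|\tau|+|\eta|+\|g\|)\|h\| .\tag{3}
$$

Here the *phase map* $\mathcal K$ and the linear operator $L_g$ do not depend on $n$. The map $\mathcal K$ is holomorphic in $(g,\tau,\eta)$ near $0$ and commutes with the addition of constants.

Two links form a *pair* if their phase maps are mutually inverse. Products of links are links, and pairs can be composed.

We use Laplace's method in its standard analytic form [13]. Let the exponent on the real unit ball be $N(\psi-Q)$, where $Q$ is a fixed positive definite quadratic form and $\psi$ is holomorphic and small on a fixed complex neighbourhood. There is one nearby critical point. It is $O(|\nabla\psi(0)|)$, and the critical value of $\psi-Q$ is $\psi(0)+O(|\nabla\psi(0)|^2)$. The integral equals the Gaussian term at this point, up to an error in the holomorphic amplitude of $O(1/N)$ times its supremum.

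We need three kinds of pairs. All the operators have norm at most $C^n$.

**a. Substitutions.** Let
$$K\varphi=e^{nT(s)}\mathfrak a(s)\,\varphi(s+\upsilon(s)),$$
where $T$, $\upsilon$ and $\mathfrak a-1$ are holomorphic in $(\tau,\eta)$ and $O(|\tau|+|\eta|)$. The amplitude $\mathfrak a$ may be a matrix. Then $K$ and its inverse form a pair, with $\mathcal K(g)=T+g(\cdot+\upsilon)$.

**b. Multipliers.** Let $M(\xi)=e^{nT(\xi)}(\mathfrak a(\xi)+O(1/n))$ be holomorphic for $|\xi|\le1/4$. Assume that $T$ is holomorphic in $\eta$, that $T=O(|\xi|^2+|\eta|)$, and that $\mathfrak a=1+O(|\xi|+|\eta|)$. Fix a small $\xi_1>0$, put $N=n\xi_1$, and define

$$
K\sum_j\varphi_je^{js}=\sum_{|j|\le N/2}M(j/n)\varphi_je^{js}.
$$

To verify (2), we compare $K\varphi$ with

$$
\frac N\pi\int_{|v|<1}M(\xi_1\bar v)\,\varphi(s+v)\,e^{-N|v|^2}\,d^2v .\tag{4}
$$

Write $M(\xi_1w)=\sum M_lw^l$. For small $\xi_1$ and $\eta$, its supremum $M_*$ on $|w|\le1$ is at most $2e^{N/10}$. The integral (4) multiplies $e^{js}$ by

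$$
\sum_lM_l\,(j/N)^l\Big(1-e^{-N}\sum_{l'\le l}N^{l'}/l'!\Big).
$$

For $|j|\le N/2$ this differs from $M(j/n)$ by at most $2M_*e^{-N/2}$. For every $j$ it is at most $M_*e^{|j|}$, by (4). With $\ell\ge4$, therefore, (4) differs from $K\varphi$ by $O(e^{-N/3}\|\varphi\|)$.

Now apply Laplace's method to (4), with $\xi_1\psi=T(\xi_1\bar v)+g(s+v)$. The gradient at $0$ is $O(|\eta|+\|g\|)$. The normalized Hessian determinant is $1-\psi_{vv}\psi_{\bar v\bar v}=1+O(\|g\|)$. This gives (2) and (3).

The product of the operators for $M$ and $1/M$ is $1+O(e^{-N/2})$. Letting $n\to\infty$ shows that they form a pair.

**c. Gaussian transforms.** Let $V(v)=v^2/2+O(v^3)$ be a fixed holomorphic function, and let $V^*$ be its Legendre transform. Put

$$
P(\zeta,v)=\frac4\sigma\big(\zeta v-V(v)-V^*(\zeta)\big).
$$

Let $d$ have the direction of $\sqrt\sigma$ and modulus $c|\tau|$, with $c$ small. Define

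$$
\mathcal GA(\zeta)=\sqrt{\frac2{\pi\sigma}}\int_{\zeta-d}^{\zeta+d}e^{P}A(v)\,dv,\qquad
\mathcal G'E(v)=-i\sqrt{\frac2{\pi\sigma}}\int_{v-id}^{v+id}e^{-P}E(\zeta)\,d\zeta .\tag{5}
$$

We apply these to functions $\zeta^n\varphi(s)$, $\zeta=\tau e^s$, and regard them as operators on $\varphi$. With $v=\zeta+\sqrt t\,u$, the exponent of $\mathcal G$, divided by $n$, is

$$
P/n+\log(v/\zeta)+g\big(\log(v/\tau)\big)=g(s)-2u^2+O\big(|\tau|+|\tau|^{1/2}|u|+|\tau||u|^2\big).
$$

The part $|u|>1$ is exponentially smaller than the rest. The critical point moves $s$ by $O(\tau)$, and the Hessian is $-4+O(\tau)$. This gives (2) and (3).

In the variable $(v-\zeta)/\tau^2$, the critical point equation divided by $\tau$ is holomorphic and nondegenerate at $\tau=0$. So $\mathcal K$ is holomorphic in $\tau$. The same arguments apply to $\mathcal G'$. The two phase maps are a Legendre transform and its inverse, so the operators form a pair.

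We now glue two annuli,

$$
\mathcal A_1:\ e^{-3\ell}|\tau|\le|\zeta|\le e^{3\ell}/|\eta|,\qquad
\mathcal A_2:\ e^{-3\ell}|q/\eta|\le|\zeta|\le e^{3\ell}|\tau| ,
$$

along two overlaps $|\mathrm{Re}\,s|\le3\ell$. On the *first* overlap, $\zeta=\tau e^s$ in both annuli. On the *second*, the point $e^s/\eta$ of $\mathcal A_1$ is identified with the point $qe^s/\eta$ of $\mathcal A_2$.

At each overlap, the annulus that continues to larger $\mathrm{Re}\,s$ is called *outer* and the other *inner*. Thus $\mathcal A_1$ is outer at the first overlap and inner at the second. A Laurent mode that decays across $\mathcal A_i$, from one overlap to the other, gains a factor $O(\delta_i)$, where

$$
\delta_1=|\tau\eta|,\qquad \delta_2=|\tau^2\eta|/4,\qquad \delta_1\delta_2=|q| .
$$

**Lemma 1.** *Let a pair $K_i,K_i'$ of width $\ell$ be given at the $i$-th overlap. There are holomorphic functions $g_i=O(|\tau|+|\eta|)$ on $\mathcal A_i$, and a number $\Phi$, such that*

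$$
\mathcal K_1(g_1)=g_2,\quad \mathcal K_1'(g_2)=g_1,\qquad \mathcal K_2(g_2)=g_1+\Phi,\quad\mathcal K_2'(g_1)=g_2-\Phi .
$$

*The number $\Phi$ is holomorphic in $(\tau,\eta)$ near $0$ and vanishes at $0$.*

*Proof.* Take as unknowns $\Pi_+g_{\rm in}$ on $\mathrm{Re}\,s\le3\ell$ and $\Pi_-g_{\rm out}$ on $\mathrm{Re}\,s\ge-3\ell$, at both overlaps. They determine $g_1,g_2$ up to constants. Impose

$$
\Pi_+g_{\rm in}=\Pi_+\mathcal K(g_{\rm out})\ \text{ on }\mathrm{Re}\,s=3\ell,\qquad
\Pi_-g_{\rm out}=\Pi_-\mathcal K'(g_{\rm in})\ \text{ on }\mathrm{Re}\,s=-3\ell .
$$

The terms $\Pi_+g_{\rm out}$ and $\Pi_-g_{\rm in}$ come from the other overlap, so they carry factors $\delta_i$. By (3) and Cauchy's estimate, $\mathcal K-1$ and $\mathcal K'-1$ have small Lipschitz constants on a small ball. The system is therefore a contraction. Its solution is $O(|\tau|+|\eta|)$ and holomorphic in the parameters.

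The function $y=g_{\rm in}-\mathcal K(g_{\rm out})$ has no positive modes, and $y'=g_{\rm out}-\mathcal K'(g_{\rm in})$ has no negative modes. Near $\mathrm{Re}\,s=-2\ell$ we have $y=\mathcal K(g_{\rm out}-y')-\mathcal K(g_{\rm out})$. The Lipschitz bound gives

$$
\sup_{\mathrm{Re}\,s\ge-2\ell}|\Pi_-y|\le\tfrac12\sup_{\mathrm{Re}\,s\le2\ell}|\Pi_+y'| .
$$

The same holds with the two suprema exchanged. Hence $y$ and $y'$ are constants, and $y'=-y$. We add a constant to $g_2$ to make them vanish at the first overlap. The constant that remains at the second defines $\Phi$. ∎

**Lemma 2.** *At one overlap, suppose that*

$$
|h_{\rm in}-h_{\rm out}|\le C\epsilon\|h_{\rm out}\|+\rho\ \text{ on }\mathrm{Re}\,s=3\ell,\qquad
|h_{\rm in}-h_{\rm out}|\le C\epsilon\|h_{\rm in}\|+\rho\ \text{ on }\mathrm{Re}\,s=-3\ell,
$$

*with norms taken within distance $\ell$ of these lines. Suppose also that $\rho$ bounds $\Pi_+h_{\rm out}$ and $\Pi_-h_{\rm in}$ on $|\mathrm{Re}\,s|\le4\ell$. Let $X$ be the maximum of $|h_{\rm in}|$ and $|h_{\rm out}|$ on the overlap. Then the nonconstant parts of both functions on the overlap, and the difference of their constant terms, are $O(\epsilon X+\rho)$.*

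*Proof.* Both norms are $O(X+\rho)$. By the maximum principle, $h_{\rm in}-h_{\rm out}=O(\epsilon X+\rho)$ on the whole overlap. Now apply the projections $\Pi_\pm$, which are bounded there. ∎

## 3 The 3-disk system

Three Dirichlet disks of radius $a$ are centred at the corners of an equilateral triangle of side $R$. We write $k=|k|e^{-i\theta}$, $\alpha=\pi/6$ and $H_m=H_m^{(1)}$. Let $(r_j,\phi_j)$ be polar coordinates about disk $j$, with $\phi_j$ measured from the direction towards the centre of the triangle. An outgoing wave of class $\chi$ has the form

$$\sum_je^{ij\chi}\sum_mc_m\,i^mH_m(kr_j)e^{im\phi_j}.$$

Graf's addition theorem turns the boundary condition into the case $z=1$ of

$$
D_mc_m+z\sum_{m'}G_{mm'}c_{m'}=0,\tag{6}
$$

$$
D_m=(-1)^m\frac{H_m(ka)}{J_m(ka)},\qquad G_{mm'}=2\cos\big(\chi+(m+m')\alpha\big)\,i^{m'-m}H_{m'-m}(kR).
$$

These are the equations of Gaspard and Rice [14]. The matrix $D^{-1}G$ is of trace class on the sequences for which $c_m|m|!\,(2/|ka|)^{|m|}$ is square summable [15]. We remove the one-disk poles by setting

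$$
\Delta_\chi(k,z)=\det(1+zD^{-1}G)\prod_{|m|\le m_0}D_m ,
$$

where $m_0$ is so large that the remaining $D_m$ do not vanish. This function vanishes exactly when (6) has a nonzero solution. The resonances are the zeros of $\Delta_\chi(k,1)$, counted with multiplicity. The class $\chi=0$ splits into $A_1$ and $A_2$, and the classes $\pm2\pi/3$ are the two partners of $E$.

Let $f^\nu(\phi)=\sum c^\nu_me^{im\phi}$ be the even ($\nu=0$) and odd ($\nu=1$) parts of $\sum c_me^{im\phi}$. We use Sommerfeld's integral

$$
i^jH_j(kR)=\frac1\pi\int_\Gamma e^{iju+ikR\cos u}\,du .
$$

For $0<\theta\le3\pi/4$ we take $\Gamma$ symmetric under $u\to-u$, with $1-\cos u$ running along a ray of the lower half plane on which $|\arg(ikR(1-\cos u))|\le3\pi/8$. Then (6) becomes

$$
D_mc_m^\nu=-zb^\nu_m,\qquad b_m^\nu=W^\nu\big[e^{im\phi}+(-1)^\nu e^{-im\phi}\big],\tag{7}
$$

where

$$
W^\nu[g]=\frac1\pi\int_\Gamma(Uf)^\nu(\alpha+u)\,g(\alpha-u)\,e^{ikR\cos u}du,\qquad
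U=\begin{pmatrix}\cos\chi&i\sin\chi\\ i\sin\chi&\cos\chi\end{pmatrix}.
$$

The parameters of Section 2 are now

$$
\sigma=\frac1{ikR},\qquad t=\frac n{ikR},\qquad\eta=\frac{ika}n ,
$$

and roots of $t$ are principal. We call the parameters *admissible* if

$$
n\ge n_0,\quad 0<\theta\le\frac{3\pi}4,\quad|\eta|\le|t|\le\min(t_0,\sin\theta),\quad\log\frac1{|\eta|}\le n|t|^{-1/4}.\tag{8}
$$

Here $n_0$ is a large absolute constant and $t_0$ a small one.

We need three facts about $D_m$ for admissible parameters. The first two are

$$
|D_m|\le C^n|\eta|^{-2m-1}\quad(0\le m\le2n),\qquad |D_m|^{-1}\le(C|\eta|n/m)^{2m}\quad(m\ge n).\tag{9}
$$

The third is that, for $|m-n|\le n/3$ and up to a relative error $(C|\eta|)^n$, the number $1/D_m$ equals

$$
\frac{i\pi}2\frac{I_m(n\eta)}{K_m(n\eta)}=\frac i2\Big(\frac{en\eta}{2m}\Big)^{2m}e^{m\gamma(n\eta/m)}\big(1+O(1/n)\big),\tag{10}
$$

where

$$\gamma(Z)=2\sqrt{1+Z^2}-2-2\log\frac{1+\sqrt{1+Z^2}}2=O(Z^2).$$

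The equality in (10) is Debye's expansion [16]. It holds uniformly for real $m\ge n$ and for complex $m$ with $|m-n|\le n/3$. Together with the identity $D_m=2(-1)^m-(2i/\pi)K_m(n\eta)/I_m(n\eta)$, it gives the second and third facts.

For the first fact, put $y=ka$. The ascending series gives
$$|H_m(y)|\le C\big(1+\big|\log|y|\big|\big)e^{C|y|}m!\,(2/|y|)^m.$$
The function $\hat J(y)=m!(2/y)^mJ_m(y)$ has only real zeros, is bounded by $e^{|\mathrm{Im}\,y|}$, and is at least $1$ on the imaginary axis. So $|\mathrm{Im}\,y|-\log|\hat J|$ is nonnegative and harmonic in the lower half plane. Harnack's inequality bounds it by $2|y|/\sin\theta\le2n$. Hence $|\hat J|\ge e^{-2n}$, and the first fact follows.

## 4 Zeros of the spectral determinant

Steps 2 and 3 below construct two pairs of links, one for the flight between the disks and one for the scattering on a disk. Their phase maps do not depend on $\chi$ or $\nu$. Let $\Phi$ be the number given by Lemma 1.

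In the variable $\zeta$ the phase maps depend on $\tau$ only through $t$. By uniqueness of the fixed point, $\Phi$ is therefore a convergent power series in $(t,\eta)$ without constant term. Define

$$
\lambda_{n,\nu}=i(\cos\chi)^{1-2\nu}(-\eta^2/4)^\nu\sqrt t\,(eq)^ne^{ikR+n\Phi},\qquad
\mu_\nu=-z\lambda_{n,\nu}(\cos\chi)^{2\nu-1}.
$$

Thus $\mu_1=-\eta^2\mu_0/4$. We consider $z$ in the *window*

$$
\tfrac12|t|^{1/2}\le|\mu_0|\le2|t|^{1/2}/|q| .\tag{11}
$$

In the window, $|q|\,|\mu_\nu|^{\pm1}\le2|t|^{1/2}$ for both values of $\nu$.

**Proposition.** *For admissible parameters, $\Delta_\chi(k,\cdot)$ has exactly two zeros $z_{n,0},z_{n,1}$ in the window. They are simple, and*

$$
-1/z_{n,\nu}=\lambda_{n,\nu}\exp\big(\Phi_1+O(1/n)\big),
$$

*where $\Phi_1=O(|t|^{1/3})$ depends only on $t,\eta,\chi,\nu$. For $\chi=0$ the corresponding solution of (6) has parity $\nu$.*

The proof has six steps. In the first four, $z$ is any zero in the window and $f$ is a corresponding solution.

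**1. Rough bounds.** With $\zeta=\cos\phi-\cos\alpha$, define

$$
F^\nu(\zeta)=\frac{f^\nu(\phi)}{(2\sin\phi)^\nu},\qquad
\beta^\nu(p)=W^\nu\big[(2\sin\phi)^\nu e^{p\zeta}\big]=\sum_jw^\nu_j\frac{p^j}{j!}.
$$

The function $F$ is entire, and $\beta$ is holomorphic for $|p|\le c/|\sigma|$. Put $v=\cos\alpha-\cos(\alpha-u)$ and $V(v)=(1-\cos u)/4=v^2/2+O(v^3)$. Set

$$
E(\zeta)=B^{-1}e^{-4V^*(\zeta)/\sigma}\beta(-4\zeta/\sigma),\qquad B=\sqrt{2\sigma/\pi}\;e^{ikR}.
$$

We normalize $f$ so that the larger of $\sup_{\mathcal A_1}|\zeta^{-n}F|$ and $\sup_{\mathcal A_2}|\zeta^{-n}E|$ is $1$.

Write $X\preceq Y$ for $X\le C^n|\eta|^{-C}Y$, and put $\beta_0=|B||t|^n$. By (11), $|z|\beta_0\preceq|\eta|^{-2n}\preceq|z|\beta_0$.

The normalization gives $|f|\preceq1$ for real $\phi$, and $|\beta|\preceq\beta_0$ on $|p|=n$. The test function in (7) is $(2\sin\phi)^\nu$ times a polynomial in $\zeta$ of degree at most $m$. We bound its coefficients by Cauchy's estimate on $|\zeta|=1+m/n$. This yields

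$$
|c_m|\preceq1,\qquad |w_j|\preceq\beta_0\,j!/n^j,\qquad|b_m|\preceq\beta_0\big(C(1+m/n)\big)^m .\tag{12}
$$

Now insert (9) and (12) in (7). Note also that $w_j$ is a combination of $b_0,\dots,b_{j+1}$ with coefficients at most $C^{j+1}$. We obtain

$$
|c_{\pm m}|\preceq|\eta|^{-2n}(C|\eta|^2n/m)^m\quad(m\ge n),\qquad |b_m|,|w_m|\preceq\beta_0|\eta|^{2(n-m)}\quad(0\le m\le n).\tag{13}
$$

In particular, $|f(\phi)|\preceq\exp(Cne^{|\mathrm{Im}\,\phi|})$ for all $\phi$.

We call an error *negligible* if, in the normalization above, it is $\preceq|\eta|^{cn}+e^{-cn/|\tau|}$. Links preserve negligibility. By (8), a negligible error is at most $e^{-n}|\eta|^{10}$.

**2. The flight.** Near $v=0$ define

$$
A^\nu(v)=-\tfrac12\frac{du}{dv}\,\big(2\sin(\alpha-u)\big)^\nu(Uf)^\nu(\alpha+u).
$$

Then $A(v)=(1+O(v))\,UF(v+O(v^2))$. So on the first overlap, $A$ comes from $UF$ by a substitution. By the maximum principle, $|A(v)|\le C^n(|\tau|+|v|)^n$ for $|v|\le v_0$, a small constant.

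Let $|\zeta|\asymp|\tau|$. By the bound on $f$, the part of $\Gamma$ outside a fixed neighbourhood of $0$ contributes $\preceq e^{-cn/|t|}$ to $E(\zeta)$. The rest is $\sqrt{2/\pi\sigma}\int e^PA\,dv$. We move this path to the line $\zeta+\mathbb Rd$, with connecting pieces that are equally small. On that line $\mathrm{Re}\,P\le-|v-\zeta|^2/|\sigma|$ for $|v-\zeta|\ge|d|$, and $|d|^2/|\sigma|=cn/|\tau|$. Hence $E=\mathcal GA$ up to a negligible error.

For the converse, insert the integral over $|v'|\le v_0$ in $\mathcal G'E(v)$ and integrate over $\zeta$. The result is

$$
\frac1{2\pi i}\int A(v')\,e^{-4(V(v')-V(v))/\sigma}\,\frac{e^{4(v+id)(v'-v)/\sigma}-e^{4(v-id)(v'-v)/\sigma}}{v'-v}\,dv' .
$$

Move the paths of the two terms to the lines $v\pm id+\mathbb Rd$, respectively. The residue gives $A(v)$. On the new paths the exponents have real part at most $-|v'-v|^2/|\sigma|$, and $|v'-v|\ge|d|$. Hence $A=\mathcal G'E$ up to a negligible error.

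Thus $\zeta^{-n}UF$ and $\zeta^{-n}E$ are related in both directions by a pair $K_1,K_1'$.

**3. The disk.** Put $S(Z)=\sum_{j\le2n}w_jZ^j$, and consider the four series

$$
\beta(n\eta e^s),\qquad S(\eta e^s),\qquad{\sum_{m\le2n}}'b_m(\eta e^s/2)^m,\qquad\sum_mc_m(2e^s/\eta)^m .
$$

The prime halves the term $m=0$. By (12) and (13), the term of index $j$ is $\preceq C^{|j|}|\eta|^{|j-n|}$, in units of $\beta_0|\eta|^n$ for the first three series and of $|\eta|^{-n}$ for the last. So the terms with $|j-n|\ge cn$ are negligible, and the truncation in a multiplier link is harmless in either direction.

Let $T_0(\xi)=(1+\xi)\log(1+\xi)-\xi$. We pass from $E$ to $F$ in five operations, one component at a time.

* At $\zeta=qe^s/\eta$ we have $-4\zeta/\sigma=n\eta e^s$. So the first series is $E$ multiplied by $Be^{4nV^*(\zeta)/t}$, where $V^*(\zeta)/t=O(t\eta^2)$.

* The second series comes from the first by the multiplier $j!/n^j$. For $j=n(1+\xi)$ this is
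$$\frac{n!}{n^n}\,e^{nT_0(\xi)}\big(\sqrt{1+\xi}+O(1/n)\big).$$

* Let $Q(r)=1-2r\cos\alpha+r^2$. The Poisson kernel and its conjugate give
$$
{\sum_m}'b_m^\nu r^m=\frac{(1-r^2)^{1-\nu}(ir)^\nu}{Q(r)}\,S^\nu\Big(\frac{2r}{Q(r)}\Big)\quad\bmod r^{2n+1}.
$$
The right side is $\preceq\beta_0$ for $|r|\le1/10$, so the remainder is negligible at $r=\eta e^s/2$. This operation is a substitution times $(i\eta e^s/2)^\nu$.

* The fourth series comes from the third by the multiplier $-z(2/\eta)^{2m}/D_m$. For $m=n(1+\xi)$, formula (10) turns this into
$$
-\tfrac{iz}2e^{2n}\exp\Big(-2nT_0(\xi)+n(1+\xi)\gamma\big(\tfrac{\eta}{1+\xi}\big)\Big)\big(1+O(1/n)\big).
$$
The shift of the index by $\nu$ changes only the amplitude, by a factor $1+O(|\xi|+|\eta|+1/n)$.

* The fourth series is $f$ at $e^{i\phi}=2e^s/\eta$, where $\zeta=(e^s/\eta)(1+O(\eta))$. So $F$ follows by a substitution times $(i\eta e^{-s}/2)^\nu$.

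The constant factors between $\zeta^{-n}E$ and $\zeta^{-n}F$ multiply to

$$
B\,q^n\,\frac{n!}{n^n}\Big(-\frac{iz}2e^{2n}\Big)\Big(\frac{i\eta}2\Big)^{2\nu}=\mu_\nu e^{-n\Phi}\big(1+O(1/n)\big).
$$

So on the second overlap, $\mu_\nu e^{-n\Phi}\zeta^{-n}E^\nu$ and $\zeta^{-n}F^\nu$ are related in both directions by a pair $K_2,K_2'$, up to negligible errors.

**4. Location of the zeros.** With the phases of Lemma 1, write

$$F=\zeta^ne^{ng_1}h_1,\qquad E=\zeta^ne^{ng_2}h_2.$$

Let $\bar h_i\in\mathbb C^2$ be the constant Laurent terms. Lemma 2 applies to $(Uh_1,h_2)$ at the first overlap and to $(\mu_\nu h_2^\nu,h_1^\nu)$ at the second. Call the corresponding maxima $X$ and $Y_\nu$. Let $X_*$ be the maximum of $|h_1|$ and $|h_2|$ on the whole annuli. Since $g_i=O(\epsilon)$, the negligible errors are now at most $|\eta|^{10}X_*$.

At the second overlap we can take $\rho=C(\delta_1+|\mu_\nu|\delta_2)X+|\eta|^{10}X_*$. The smaller of the two constant terms there is at most $\min(1,|\mu_\nu|)X$. Lemma 2 gives

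$$
Y_\nu\le C\Omega_\nu X+C|\eta|^{10}X_*,\qquad\Omega_\nu=\min(1,|\mu_\nu|)+\delta_1+|\mu_\nu|\delta_2 .
$$

By the maximum principle, $X_*\le X+\sum_\nu(1+1/|\mu_\nu|)Y_\nu$. Also $|\mu_\nu|^{\pm1}\le C|\eta|^{-3}$. Hence $X_*\le C|\eta|^{-3}X$, and the terms containing $X_*$ can be absorbed in $\delta_1X$.

At the first overlap we can then take

$$
\rho=C\sum_\nu\Big(\delta_1+\frac{\delta_2}{|\mu_\nu|}\Big)\Omega_\nu X\le C\sum_\nu\Big(\delta_1+\delta_2+|q||\mu_\nu|+\frac{|q|}{|\mu_\nu|}\Big)X\le C\epsilon X .
$$

Therefore $X\le C|\bar h_1|$, so $\bar h_1\neq0$, and $\bar h_2=U\bar h_1+O(\epsilon|\bar h_1|)$. The constant terms at the second overlap now give

$$
\big|\bar h_1^\nu-\mu_\nu(U\bar h_1)^\nu\big|\le C\epsilon(1+|\mu_\nu|)\,|\bar h_1|,\qquad\nu=0,1.\tag{14}
$$

Consequently

$$
\big|\det(1-\mathrm{diag}(\mu_0,\mu_1)U)\big|\le C\epsilon(1+|\mu_0|)(1+|\mu_1|).
$$

This determinant is $1-(\mu_0+\mu_1)\cos\chi+\mu_0\mu_1$, and $\mu_1=O(\eta^2\mu_0)$. Hence

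$$
\frac{|1-\mu_0\cos\chi|}{1+|\mu_0|}\cdot\frac{|1-\mu_1/\cos\chi|}{1+|\mu_1|}\le C\epsilon .
$$

Since $\mu_1/\mu_0$ is small, one of the two factors is bounded below. So every zero in the window satisfies

$$
1+z\lambda_{n,\nu}=O(\epsilon)\quad\text{for }\nu=0\text{ or }\nu=1.\tag{15}
$$

**5. Existence and simplicity.** Fix $n,\theta,\nu$, and vary $|t|$ and $|\eta|$ by varying $R$ and $a$. By (15), the number of zeros in the disc $|1+z\lambda_{n,\nu}|\le1/2$ is constant along admissible paths.

For any fixed $p_0\ge1$ we can reach the regime $|\eta|=|t|^{p_0}$, $t\to0$. We first raise $|\eta|$ to $|t|$, then decrease both together, and then decrease $|\eta|$. We count the zeros in this regime, taking $p_0$ large in terms of $n$. Constants in this step may depend on $n$.

Let $m_*=n+\nu$, and divide (6) by $zB$. In the disc, (9) and (10) give:

* $D_m/zB=O(|\eta|)$ for $|m|<m_*$;
* $|D_{m_*}/zB|\asymp|\sigma|^n$;
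* $|zB/D_m|\le C^m|t|^{-n}|\eta|^{2(m-m_*)}/m!^2$ for $m>m_*$.

Sommerfeld's integral gives $|G_{mm'}/B|\le C^{1+|m|+|m'|}|m|!\,|m'|!$. Hence we may eliminate the modes above $m_*$ and drop $D_m$ below $m_*$. This changes the remaining finite matrix by $O(|t|^{p_0-n})$.

We express this matrix in the basis $(2\sin\phi)^{\nu'}(\zeta/\sqrt\sigma)^j$, $j+\nu'\le m_*$, ordered lexicographically in $(j,\nu')$. As $t\to0$, the form $W/B$ tends to $\mathcal M\otimes U$. Here $\mathcal M_{jj'}$ is $(1/2)^j(-1/2)^{j'}$ times the $(j+j')$-th moment of the standard Gaussian. By Hermite orthogonality, the pivots of $\mathcal M\otimes U$ in Gaussian elimination are

$$
j!\,(-1/4)^j(\cos\chi)^{1-2\nu'}\ne0 .
$$

The term $D_{m_*}/zB$ enters two diagonal entries. The one at $(n,\nu)$ is of order one. If $\nu=0$, the other is at $(n-1,1)$ and tends to zero. If $\nu=1$, it is at $(n+1,0)$ and tends to infinity, which removes that index.

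In both cases the normalized determinant is asymptotic to a nonzero multiple of $1+1/(z\tilde\lambda)$, where

$$
\tilde\lambda=(\cos\chi)^{1-2\nu}B\,n!\,\sigma^n\,\frac{J_{n+\nu}(ka)}{H_{n+\nu}(ka)}.
$$

By Stirling's formula, $\tilde\lambda/\lambda_{n,\nu}$ tends to a limit that is close to $1$ for $n\ge n_0$. Rouché's theorem gives exactly one zero in the disc. For $\chi=0$ the argument applies to the even and odd factors of the determinant separately, and this fixes the parity.

**6. The correction $\Phi_1$.** Take two integers $n<n'$ with the same $t,\eta,\chi,\nu$, and mark the quantities belonging to $n'$ by primes. By (15), $\mu_\nu=(1+\kappa)\mu_\nu'$ with $\kappa=O(\epsilon)$. The same $\kappa$ serves for both components.

Row $1-\nu$ of (14) gives $|\bar h_1|\le C|\bar h_1^\nu|$. Indeed, $\mu_1$ is small if $\nu=0$, while $\mu_0$ is large and $U_{00}\ne0$ if $\nu=1$. So we can normalize both solutions by $\bar h_1^\nu=\bar h_1'^{\,\nu}=1$.

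The phases $g_i$ and the operators $L_g$ do not depend on $n$. Hence Lemma 2 applies to the differences of the two solutions, namely to $(Uh_1-Uh_1',\,h_2-h_2')$ and to $(\mu_jh_2^j-\mu_j'h_2'^{\,j},\,h_1^j-h_1'^{\,j})$. The extra errors are $O(1/n)$ at the first overlap and $O(\Omega_j/n)$ at the second.

Let $\tilde X$ and $\tilde Y_j$ be the maxima of these differences, and put $\omega=\bar h_1-\bar h_1'$. The estimates of step 4 give in turn

$$
\tilde Y_j\le C\Omega_j(\tilde X+|\kappa|+1/n),\qquad \tilde X\le C(|\omega|+\epsilon|\kappa|+1/n),
$$

$$
\big|\omega^j-\mu_j(U\omega)^j-\kappa\mu_j'\bar h_2'^{\,j}\big|\le C(1+|\mu_j|)\big(\epsilon|\omega|+\epsilon|\kappa|+1/n\big).
$$

For $j=1-\nu$ we have $\mu'_j\bar h_2'^{\,j}=O(\epsilon(1+|\mu_j|))$. Since $\omega^\nu=0$, this row gives $|\omega|\le C(\epsilon|\kappa|+1/n)$. For $j=\nu$ we have $\mu'_j\bar h_2'^{\,j}=1+O(\epsilon)$, and so $\kappa=O(1/n)$.

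Thus $-\log(-z_{n,\nu}\lambda_{n,\nu})$ converges at the rate $1/n$. We call the limit $\Phi_1$. By (15) it is $O(|t|^{1/3})$. ∎

## 5 Results and conclusions

Put $\Lambda=\log(R/a)$ and $\theta_0=(a/R)^{1/3}$, and define

$$
\Sigma=\{k:\ \theta_0\le\theta\le\pi/2,\ \ R|\mathrm{Im}\,k|\ge3\Lambda^2\},
$$

$$
\mathcal U=\{x:\ \theta_0/2<-\arg x<3\pi/4,\ \ \Lambda<R|\mathrm{Im}\,x|<3\Lambda\}.
$$

A *lattice point* of class $\chi$ is a solution $k$ of (1), for some $\nu$ and some $n>\Lambda$ with $k/n\in\mathcal U$. On $\mathcal U$ let

$$
\Psi(x)=ixR+\log\frac{e\,xa^2}{4iR}+\Phi\Big(\frac1{ixR},\,ixa\Big).
$$

**Theorem.** *Let $R/a$ exceed a sufficiently large absolute constant.*

*(i) In each class $\chi$, every resonance in $\Sigma$ is simple and lies within $C/(nR)$ of exactly one lattice point. Every lattice point in $\Sigma$ lies within this distance of exactly one resonance of its class. Here $n\asymp R|\mathrm{Im}\,k|/\Lambda$. For $\chi=0$, the values $\nu=0$ and $\nu=1$ give the $A_1$ and $A_2$ resonances.*

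*(ii) Fix $R$, $a$ and $\theta_0\le\theta_1<\theta_2\le\pi/2$. The total number of resonances in $\Sigma$ with $\theta_1\le\theta\le\theta_2$ and $|k|\le r$ is $\mathcal Cr^2+O(r)$, where*

$$
\mathcal C=\frac3{2\pi}\int\frac{|\Psi'(x)|}{|x|^2}\,|dx|
=\frac{3R^2}{2\pi}\Big(1+O\Big(\frac{\log\Lambda}\Lambda\Big)\Big)\int_{\theta_1}^{\theta_2}\frac{d\theta}{2\Lambda+\log\sin\theta}.\tag{16}
$$

*The first integral runs over the arc of $\mathrm{Re}\,\Psi=0$ in the sector. The classes $A_1$, $A_2$ and $E$ contribute the fractions $1/6$, $1/6$ and $2/3$.*

*Proof.* For $x=k/n\in\mathcal U$ we have $|t|\asymp\sin\theta/\Lambda$ and $|t\eta|=a/R$. So the parameters are admissible when $n>\Lambda$. The function $\Phi_1$ is holomorphic in $x$, being a uniform limit of holomorphic functions. Moreover,

$$
\mathrm{Re}\,\Psi=R|\mathrm{Im}\,x|-2\Lambda-\log\sin\theta+O(\log\Lambda),\qquad\Psi'=iR\,(1+O(t)).\tag{17}
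$$

Hence $\mathrm{Re}\,\Psi\le-\Lambda/2$ on the upper edge of $\mathcal U$, and $\mathrm{Re}\,\Psi\ge\Lambda/2$ on the lower edge.

Fix $k\in\Sigma$ and let $n$ run through the integers with $k/n\in\mathcal U$. All of them exceed $\Lambda$. The modulus of $\lambda_{n,0}$ falls from above $e^{c\Lambda^2}$ to below $e^{-c\Lambda^2}$, by a factor $|q|(1+O(|t|+1/n))$ at each step. The ends of the window (11) have ratio $4/|q|$. So $z=1$ lies in the window for some $n$.

By the Proposition, $k$ is therefore a resonance if and only if $z_{n,\nu}(k)=1$ for some $(n,\nu)$. The pair is unique, because $\lambda_{n,1}/\lambda_{n,0}=O(\eta^2)$ and $\lambda_{n+1,0}/\lambda_{n,1}=O(t)$.

The solutions of this equation in $\Sigma$, and those of (1), satisfy $\mathrm{Re}\,\Psi(k/n)=O(1)$. By (17) they lie well inside the convex set $n\,\mathcal U$. There (17) and Cauchy's estimate give

$$
\frac d{dk}\log(-1/z_{n,\nu})=iR\,(1+O(1/\Lambda)).
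$$

The same holds for the logarithm of $\lambda_{n,\nu}e^{\Phi_1}$, which is the left side of (1). Both logarithms are thus univalent, and they differ by $O(1/n)$. It follows that the resonances are simple, and Rouché's theorem matches them with the lattice points to within $O(1/(nR))$. Distinct lattice points of one class are at least $c/R$ apart, and so are distinct resonances. This proves (i).

For (ii), the resonances with given $\chi$ and $\nu$ are labelled by integers $(n,j)$ with
$$\Psi(k/n)=2\pi ij/n+O(1/n).$$
Constants here may depend on $R$ and $a$. Thus $k=n\,x(j/n)+O(1)$, where $x(s)=\Psi^{-1}(2\pi is)$ parametrizes the curve $\mathrm{Re}\,\Psi=0$. By (17), this curve meets each ray once and transversally.

Up to $O(r)$, we are counting the integer points in the $r$-fold dilate of a fixed region with piecewise smooth boundary. The area of that region is

$$
\frac12\int\frac{ds}{|x(s)|^2}=\frac1{4\pi}\int\frac{|\Psi'|}{|x|^2}\,|dx| .
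$$

There are six choices of $(\chi,\nu)$. This gives the first formula in (16) and the three fractions.

By (17), on the curve we have $R|x|\sin\theta=2\Lambda+\log\sin\theta+O(\log\Lambda)$. The curve has slope $O(t)$, so $|dx|=|x|(1+O(1/\Lambda))\,d\theta/\sin\theta$. The second formula follows. ∎

For well separated disks, the one-to-one identification of resonances observed in Ref. [1] thus has an exact counterpart at unlimited depth and in every symmetry class. The resonances lie on strings. Neighbours on a string are about $2\pi/R$ apart. In a fixed sector, consecutive strings with the same $\chi$ and $\nu$ are about $2\log(R/a)/R$ apart.

The resulting density is approximately $3R^2/(2\pi\log(R/a))$ per unit area of the $k$ plane. Three isolated disks have only $O(a^2r^2)$ resonances with $|k|\le r$ in this region. Multiple scattering therefore increases the count by an unbounded factor as $R/a\to\infty$.

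The result has two limitations. We have not evaluated the threshold for $R:a$, so the theorem makes no claim at the value $6$ used in Ref. [1]. It also leaves out the sector $\theta<(a/R)^{1/3}$ along the real axis, which contains the long-lived resonances.
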